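\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\jin}{j_{\mathrm{in}}}
\newcommand{\jout}{j_{\mathrm{out}}}

\title{$Q$-Polynomial Schemes, Designs in Spaces of Rank One,\\ and $p$-adic Zeros of Quasi-Orthogonal Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a $t$-design with $s$ non-zero distances in a compact connected symmetric space of rank one other than the circle. We improve the classical inequality $t\leqslant 2s$ to $t\leqslant s+O(s/\sqrt{\log s})$, and to the explicit inequality $10t\leqslant 19s+12$, both uniformly in the space. In particular, the designs with $t\geqslant 2s-2$, which carry $Q$-polynomial association schemes, have $s\leqslant 32$, and sharp configurations have $s\leqslant 22$. The standard embedding of any $Q$-polynomial scheme with $d$ classes and first multiplicity at least three has strength at most $d+O(\log d)$. On the $P$-polynomial side, we show that a distance-regular graph with valency at least three, diameter $D$, and head $r$ satisfies $r=O((D-r)\log D)$, and that $2r\leqslant D+O(\log D)$ if its eigenvalues are integers. The proofs count zeros of quasi-orthogonal polynomials in $p$-adic fields.
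\end{abstract}

\section{Introduction}

Association schemes that are both $P$- and $Q$-polynomial play among finite structures the role of the compact symmetric spaces of rank one; cf.~\cite{BI,BCN,DKT}. Leonard's theorem \cite{Leonard} places their spherical functions in the Askey scheme. Lee \cite{Lee} and Lee and Tanaka \cite{LT} found double affine Hecke algebras behind these functions, in the latter case for the dual polar graphs. All of this requires the two polynomial properties at once. Bannai and Ito \cite{BI} conjectured that a primitive scheme with sufficiently many classes cannot have one without the other. There are two classical ways to obtain just one of them. A finite set may imitate a symmetric space of rank one to a high order, or a finite graph may imitate a tree. This paper is about how far either imitation can go.

Delsarte, Goethals, and Seidel \cite{DGS} showed that a spherical $t$-design with $s$ non-zero distances satisfies $t\leqslant 2s$, and that it carries a $Q$-polynomial scheme with $s$ classes if $t\geqslant 2s-2$. See \cite{Hoggar} for the projective spaces. The designs with $t\geqslant 2s-2$ include the codes attaining Levenshtein's bound \cite{Lev}. Those with $t\geqslant 2s-1$ are the \emph{sharp configurations}, which are universally optimal by a theorem of Cohn and Kumar \cite{CK}. Outside the circle, the largest known value of $s$ for a sharp configuration is $6$, attained by the minimal vectors of the Leech lattice. Bannai and Damerell \cite{BD}, and Bannai and Hoggar \cite{BH}, bounded $t$ for the \emph{tight} designs. Whether $t$ is bounded under the weaker condition $t\geqslant 2s-2$ is a long-standing question; cf.~\cite{BB,BNS}. Boyvalenkov, Nozaki, and Safaei \cite{BNS} showed that the inner products of such a spherical design with $s\geqslant3$ are rational, except for the icosahedron. The strength of schemes with both polynomial properties is studied in \cite{LMMST}. To our knowledge, even $t\leqslant 2s-2$ was not known for all large $s$.

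The imitation of a tree is measured by the \emph{head} $r$ of a distance-regular graph, that is, the number of columns of the intersection array that equal the first one. For a triangle-free graph, the girth is $2r+2$ or $2r+3$. We have $r\leqslant D-1$, where $D$ is the diameter. Feit and Higman \cite{FH}, Bannai and Ito \cite{BI73}, Damerell \cite{Dam}, and Fuglister \cite{Fug} bounded $r$ in cases of equality. For each fixed valency at least three, graphs with $r$ close to $D$ were treated in \cite{BKM}, and $D$ itself is bounded by \cite{BDKM}.

Our first main result, Theorem~\ref{main1}, gives
\[
10t\leqslant 19s+12, \qquad t\leqslant s+O\bigl(s/\sqrt{\log s}\bigr)
\]
for all designs in all compact connected symmetric spaces of rank one other than the circle. This answers the question above. Hence the construction of Delsarte, Goethals, and Seidel cannot give a counterexample to the conjecture of Bannai and Ito. Our second main result, Theorem~\ref{main2}, shows that $D-r$ is at least of order $D/\log D$, whatever the valency $k\geqslant3$ is. We do not prove the conjecture itself, nor do we obtain absolute bounds on $t$ and $r$ in general.

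The plan of proving that the inner products are rational, and then that a certain polynomial cannot have only rational zeros, goes back to the work on tight designs \cite{BD,BH}. There the polynomial is a single Jacobi polynomial. Ours has $2s-t$ unknown parameters. Rational zeros in cases with few parameters were studied by Sawa and Uchida \cite{SU}. We use the differential equation of a quasi-orthogonal polynomial (cf.~\cite{Shohat,Ismail}), and show that almost every $3$-adic zero forces a singular point of this equation nearby. This is in the spirit of the $p$-adic Rolle theorem \cite{Robert}. The division of the $p$-adic points into discs and annuli is modelled on Stoll's work \cite{Stoll} on rational points of curves. Reduction modulo small primes was used for graphs with $r=D-1$ in \cite{Fug}.

The sections are arranged as follows. Section~\ref{S:designs} collects the facts about designs that we need, and Section~\ref{S:field} bounds the degree of the field generated by the inner products. In Section~\ref{S:quasi}, we attach to a quasi-orthogonal Jacobi polynomial a polynomial $W$ of small degree. We compare the zeros of these two polynomials over an arbitrary $3$-adic field in Section~\ref{S:local}, and with better constants over $\Q_3$ in Section~\ref{S:rational}. The main results are then derived in Sections~\ref{S:strength} and~\ref{S:DRG}.

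We fix some conventions. For a prime $p$, we embed the algebraic numbers in $\overline{\Q}_p$, and write $\nu$ for the valuation with $\nu(p)=1$. If $f=\sum_j f_jz^j$ converges on the circle $\nu(z)=\lambda$, then we put
\[
\nu_\lambda(f)=\min_j\bigl(\nu(f_j)+j\lambda\bigr),
\]
and call an index attaining the minimum \emph{dominant} at $\lambda$. The function $\nu_\lambda$ is a valuation, and so it extends to quotients. Let $f\ne0$ be a rational function with no pole on this circle. Its smallest (resp.~largest) dominant index is the number of zeros minus the number of poles in $\nu(z)>\lambda$ (resp.~$\nu(z)\geqslant\lambda$). See \cite[Chapter~6]{Robert}. Zeros and poles are counted with multiplicities. Note that moving \emph{outward} means decreasing $\lambda$.

\section{Designs in spaces of rank one}\label{S:designs}

Let $\mathbb{M}$ be a sphere of dimension at least two, a real, complex, or quaternionic projective space of projective dimension at least two, or the Cayley plane. Scale the geodesic distance $\partial$ so that the diameter is $\pi$, and call $\langle x,y\rangle:=\cos\partial(x,y)$ the \emph{inner product} of $x,y\in\mathbb{M}$. We recall some standard facts; cf.~\cite{CK,DGS,Hoggar,Lev}.

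For fixed $x$ and uniformly distributed $y$, the distribution $\mu$ of $\langle x,y\rangle$ is proportional to
\[
(1-\xi)^{\alpha_0-1}(1+\xi)^{\beta_0-1}\,d\xi, \qquad -1\leqslant\xi\leqslant1 .
\]
Here $\alpha_0=\frac12\dim\mathbb{M}$, and $\beta_0=\alpha_0,\frac12,1,2,4$ in the five respective cases. The space $L^2(\mathbb{M})$ is the orthogonal sum of irreducible subspaces $\mathcal{H}_0,\mathcal{H}_1,\dots$, and $\mathcal{H}_i\mathcal{H}_j\subset\mathcal{H}_0+\dots+\mathcal{H}_{i+j}$. The reproducing kernel of $\mathcal{H}_i$ is $v_i^*(\langle x,y\rangle)$, where the $v_i^*\in\Q[\xi]$ are orthogonal polynomials for $\mu$. We have $m_0=1$ and
\[
m_i:=\dim\mathcal{H}_i=v_i^*(1)=\frac{(2i+\alpha_0+\beta_0-1)(\alpha_0+\beta_0)_{i-1}(\alpha_0)_i}{i!\,(\beta_0)_i},\qquad i\geqslant1,
\]
where $(\cdot)_i$ is the rising factorial. It follows that
\begin{equation}\label{increasing}
m_0<m_1<m_2<\cdots .
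\end{equation}
Indeed, this is clear from the ratios $m_{i+1}/m_i$ when $\alpha_0+\beta_0\geqslant2$. The only other case is the real projective plane, where $m_i=4i+1$.

A finite set $X\subset\mathbb{M}$ with $|X|\geqslant2$ is a \emph{$t$-design} if every function in $\mathcal{H}_0+\dots+\mathcal{H}_t$ has the same average over $X$ as over $\mathbb{M}$. The largest such $t$ is the \emph{strength} of $X$. The \emph{degree} of $X$ is the number $s$ of inner products $\xi_1,\dots,\xi_s$ between distinct points of $X$. We put $\xi_0=1$.

\begin{Assumption}\label{A:design}
In this section and the next, $X$ is a $t$-design of degree $s$, and $h:=t-s\geqslant1$.
\end{Assumption}

\begin{Lemma}\label{quasi}
The polynomial $\chi_X=(\xi-\xi_1)\cdots(\xi-\xi_s)$ is orthogonal to all polynomials of degree less than $h$ with respect to $(1-\xi)\,d\mu$. In particular, $h\leqslant s$.
\end{Lemma}

\begin{proof}
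Let $\deg f<h$ and $x\in X$. The polynomial $F=(1-\xi)\chi_Xf$ has degree at most $t$, and $F(\langle x,y\rangle)=0$ for all $y\in X$. Hence $\int F\,d\mu=0$. This fails for $f=\chi_X$, so $h\leqslant s$.
\end{proof}

\section{The field of inner products}\label{S:field}

Let $A_j$, $0\leqslant j\leqslant s$, be the $0$-$1$ matrix indexed by $X$ of the relation $\langle x,y\rangle=\xi_j$. Let $\mathcal{A}$ be the complex span of the $A_j$. It consists of symmetric matrices and has dimension $s+1$, but it need not be an algebra. Define
\[
E_i=\frac1{|X|}\bigl(v_i^*(\langle x,y\rangle)\bigr)_{x,y\in X}\in\mathcal{A}.
\]
Then $E_0,\dots,E_s$ is a basis for $\mathcal{A}$, and $\operatorname{trace}(E_i)=m_i$. The design property gives
\begin{equation}\label{orth}
E_iE_j=\delta_{i,j}E_i \qquad\text{if } i+j\leqslant t.
\end{equation}
The group $G=\operatorname{Aut}(\C)$ acts entrywise on $\mathcal{A}$. Let $o_i$ be the size of the orbit of $E_i$.

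\begin{Lemma}\label{orbits}
The orbits of $E_0,\dots,E_h$ are disjoint, and their union consists of mutually orthogonal idempotents. In particular, $o_0+\dots+o_h\leqslant s+1$.
\end{Lemma}

\begin{proof}
Let $\mathcal{E}$ be the set of non-zero idempotents $E\in\mathcal{A}$ with $\mathcal{A}E=\C E$. It is $G$-invariant, and it contains $E_0,\dots,E_h$ by \eqref{orth}. For $E,E'\in\mathcal{E}$, the matrix $E'E=(EE')^{\mathsf T}$ is a scalar multiple of both $E$ and $E'$. Hence $E=E'$ or $E'E=0$. Thus $\mathcal{E}$ is linearly independent. Every matrix in the orbit of $E_i$ has trace $m_i$, so the orbits are disjoint by \eqref{increasing}.
\end{proof}

\begin{Lemma}\label{consecutive}
If $2i+1\leqslant h$, then $o_1\leqslant o_io_{i+1}$.
\end{Lemma}

\begin{proof}
Write $v_i^*v_{i+1}^*=\sum_{l=0}^{2i+1}q_lv_l^*$, where $q_l\in\Q$. Since $v_1^*v_i^*$ has degree exactly $i+1$, we have $\int v_1^*v_i^*v_{i+1}^*\,d\mu\ne0$, so $q_1\ne0$. Suppose that $g\in G$ fixes $E_i$ and $E_{i+1}$. Then it fixes their entrywise product, so that
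\[
\sum_{l=0}^{2i+1}q_lE_l=\sum_{l=0}^{2i+1}q_lE_l^g .
\]
If $E_1^g\ne E_1$, then multiplying by $E_1^g$ and using Lemma~\ref{orbits} gives $0=q_1E_1^g$, which is absurd. Hence the stabilizer of $E_1$ contains the intersection of those of $E_i$ and $E_{i+1}$.
\end{proof}

\begin{Proposition}\label{field}
Let $f=[\Q(\xi_1,\dots,\xi_s):\Q]$. The following $(i)$, $(ii)$ hold:
\begin{enumerate}
\item[$(i)$] $f\leqslant4(s+1)^2/h^2$.
\item[$(ii)$] If $s>5(2s-t)$, then $f=1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Since $v_1^*\in\Q[\xi]$ has degree one, we have $f=o_1$. Consider the pairs $\{2j,2j+1\}$ with $4j+1\leqslant h$. There are at least $h/4$ of them.

(i) By Lemma~\ref{orbits}, one of these pairs has $o_{2j}+o_{2j+1}\leqslant4(s+1)/h$. Apply Lemma~\ref{consecutive}.

(ii) Put $u=2s-t=s-h$. By Lemma~\ref{orbits}, at most $u$ of the numbers $o_0,\dots,o_h$ exceed one. Since $h\geqslant4u+1$, there are at least $u+1$ pairs. So $o_{2j}=o_{2j+1}=1$ for one of them, and Lemma~\ref{consecutive} applies.
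\end{proof}

\section{Quasi-orthogonal Jacobi polynomials}\label{S:quasi}

\begin{Assumption}\label{A:quasi}
In Sections~\ref{S:quasi}--\ref{S:rational}, $\alpha,\beta$ are positive elements of $\frac12\Z$, and $\omega\,d\xi$ is the probability measure on $[-1,1]$ proportional to $(1-\xi)^{\alpha-1}(1+\xi)^{\beta-1}d\xi$. The polynomial $\chi$ is monic of degree $n$ and has $n$ distinct real algebraic zeros. It is orthogonal with respect to $\omega$ to all polynomials of degree less than $h$, where $h\geqslant1$.
\end{Assumption}

Note that the moments of $\omega$ are rational. Put
\[
\sigma=1-\xi^2,\qquad \tau=\beta(1-\xi)-\alpha(1+\xi),\qquad \kappa=\alpha+\beta-1,\qquad \mathcal{D}=\sigma\frac{d}{d\xi}+\sigma'-\tau .
\]
Then $(\sigma\omega)'=\tau\omega$.

\begin{Lemma}\label{W}
There are polynomials $\psi$ and $W\ne0$ over the field generated by the coefficients of $\chi$ such that $\deg W\leqslant n-h$ and
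\begin{equation}\label{Weq}
\frac{W}{\chi^2}=\kappa-\mathcal{D}\Bigl(\frac{\psi}{\chi}\Bigr).
\end{equation}
\end{Lemma}

\begin{proof}
Let $\Phi(\xi)=\int\omega(y)(\xi-y)^{-1}dy$, expanded at infinity. The derivative of $\sigma(y)\omega(y)/(\xi-y)$ with respect to $y$ has integral zero. Expanding $\sigma(y)$ and $\tau(y)$ about $y=\xi$, this says that $\mathcal{D}\Phi=\kappa$. Let $\psi$ be the polynomial part of $\chi\Phi$, and let
\[
R=\chi\Phi-\psi=\sum_{j\geqslant0}\xi^{-j-1}\int y^j\chi(y)\omega(y)\,dy .
\]
Then $R\ne0$, and its leading term $\varrho\,\xi^{-N}$ has $N\geqslant h+1$. Define $W=\chi^2\mathcal{D}(R/\chi)$. This satisfies \eqref{Weq}, so that
\begin{equation}\label{Wpoly}
W=\kappa\chi^2+\sigma(\psi\chi'-\psi'\chi)-(\sigma'-\tau)\psi\chi
\end{equation}
is a polynomial. Its leading term is $(N+n+\alpha+\beta-2)\varrho\,\xi^{n+1-N}\ne0$.
\end{proof}

\begin{Lemma}\label{ODE}
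Let $S$ be the set consisting of $\pm1$ and the zeros of $W$, and let
\[
P=\frac{\alpha}{\xi-1}+\frac{\beta}{\xi+1}-\frac{W'}{W}.
\]
Then $\chi''+P\chi'+Q\chi=0$ for a rational function $Q$ all of whose finite poles lie in $S$.
\end{Lemma}

\begin{proof}
At a zero of $\chi$, formula \eqref{Wpoly} gives $W=\sigma\psi\chi'$ and $W'=\psi(\sigma\chi''+\tau\chi')$. Since $P=\tau/\sigma-W'/W$, it follows that $\chi''+P\chi'$ vanishes at every zero of $\chi$ outside $S$.
\end{proof}

\section{Zeros in a $3$-adic field}\label{S:local}

In this section and the next, $p=3$. Let $L$ be the extension of $\Q_3$ generated by the zeros of $\chi$. Let $\epsilon$ be its ramification index, and let $q$ be the order of its residue field. Put
\[
\Lambda=\log_3(4n),\qquad K=2\epsilon\Lambda .
\]
By a \emph{region} we mean an open disc $\nu(\xi-x)>\lambda_1$ or an open annulus $\lambda_1<\nu(\xi-x)<\lambda_2$ in $\overline{\Q}_3$ that does not contain $\pm1$, where $x\in L$ and $\lambda_1,\lambda_2\in\epsilon^{-1}\Z$. For a region $\mathcal{R}$, let $e(\mathcal{R})$ and $w(\mathcal{R})$ be the numbers of zeros of $\chi$ and of $W$ in $\mathcal{R}$. We will show that $e(\mathcal{R})$ cannot be much larger than $w(\mathcal{R})$.

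Fix a region $\mathcal{R}$ and write $z=\xi-x$. Each of $\xi\pm1$ has the form $c(1+y)$ or $z(1+y)$, where $c$ is a constant, $y$ is a multiple of $z$ or $z^{-1}$, and $\nu(y)>0$ on $\mathcal{R}$. Now
\[
\frac{\sigma'-\tau}{\sigma}=\frac{1-\alpha}{\xi-1}+\frac{1-\beta}{\xi+1},
\]
and binomial series with exponents in $\frac12\Z$ have coefficients in $\Z_3$. Hence there are $\gamma\in\frac12\Z$ and an analytic function $\phi$ on $\mathcal{R}$ with $(\sigma'-\tau)/\sigma=\gamma/z+\phi'/\phi$ and with $\nu_\lambda(\phi-1)>0$ on every circle in $\mathcal{R}$ centred at $x$. If $\mathcal{R}$ is a disc, then $\gamma=0$. Put
\[
g=\frac{z\phi W}{\sigma\chi^2},\qquad \Theta=z\frac{d}{dz}+\gamma .
\]
By \eqref{Weq}, we have $g=\kappa z\phi/\sigma-\Theta(\phi\psi/\chi)$. Let $u_0$ be the sum of the principal parts of $-\phi\psi/\chi$ at the zeros of $\chi$ in $\mathcal{R}$. This is a rational function with at most $e(\mathcal{R})$ poles, all simple, and
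\begin{equation}\label{analytic}
g-\Theta u_0\quad\text{is analytic on }\mathcal{R}.
\end{equation}

For all but finitely many $\lambda$, the function $g$ has a unique dominant index $j(\lambda)$. It is the number of zeros minus the number of poles of $zW/(\sigma\chi^2)$ in $\nu(z)>\lambda$. Thus $-2n-1\leqslant j(\lambda)\leqslant n$. Choose an integer $j_0$ in this range with $\nu(j_0+\gamma)$ maximal. Two integers in the range differ by at most $4n$, so
\begin{equation}\label{multipliers}
0\leqslant\nu(j+\gamma)\leqslant\Lambda \qquad (-2n-1\leqslant j\leqslant n,\ j\ne j_0).
\end{equation}
For a disc, $j_0=0$.

Let $\jout$ be the limit of $j(\lambda)$ as $\lambda$ decreases to $\lambda_1$. For an annulus, let $\jin$ be its limit as $\lambda$ increases to $\lambda_2$. Since the zeros of $\chi$ lie in $L$, the functions $g$ and $u_0$ have Laurent expansions on the collar $\lambda_1<\nu(z)<\lambda_1+\epsilon^{-1}$. For an annulus they also have expansions on $\lambda_2-\epsilon^{-1}<\nu(z)<\lambda_2$. We mark the coefficients of these expansions by superscripts ``out'' and ``in''.

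We will use the following comparison. Let $u$ be analytic on the outer collar, and suppose that
\begin{equation}\label{hyp}
\nu\bigl(u^{\rm out}_{\jout}\bigr)\leqslant\nu\bigl(g^{\rm out}_{\jout}\bigr),\qquad
\nu\bigl(u_j^{\rm out}\bigr)\geqslant\nu\bigl(g_j^{\rm out}\bigr)-\Lambda\quad(j>\jout).
\end{equation}
By the definition of $\jout$, we have $\nu(g_j^{\rm out})+j\lambda_1\geqslant\nu(g^{\rm out}_{\jout})+\jout\lambda_1$ for all $j$. So at $\lambda=\lambda_1+(2\epsilon)^{-1}$ and for $j>\jout$,
\[
\nu\bigl(u_j^{\rm out}\bigr)+j\lambda\geqslant\nu\bigl(u^{\rm out}_{\jout}\bigr)+\jout\lambda+\frac{j-\jout}{2\epsilon}-\Lambda .
\]
Hence \emph{every dominant index of $u$ at this $\lambda$ is at most $\jout+K$}. The mirror statement holds on the inner collar.

\begin{Lemma}\label{disc}
If the region $\mathcal{R}$ is a disc, then $e(\mathcal{R})\leqslant w(\mathcal{R})+K+1$.
\end{Lemma}

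\begin{proof}
Write $e=e(\mathcal{R})$ and $w=w(\mathcal{R})$. Then $\jout=1+w-2e$, so we may assume that $\jout<0$. The outer expansion of $u_0$ has only negative powers of $z$. By \eqref{analytic}, we have $g_j^{\rm out}=j\,(u_0)_j^{\rm out}$ for $j<0$. In view of \eqref{multipliers}, the function $u_0$ satisfies \eqref{hyp}. Its dominant indices are at least $-e$, because it has at most $e$ poles. Hence $-e\leqslant\jout+K$.
\end{proof}

\begin{Lemma}\label{annulus}
Let the region $\mathcal{R}$ be an annulus. If $\jin\leqslant\jout$ or $j_0\notin[\jout,\jin]$, then $e(\mathcal{R})\leqslant w(\mathcal{R})+2K$.
\end{Lemma}

\begin{proof}
With $e,w$ as before, we have $\jout-\jin=w-2e$. So we may assume that $\jout<\jin$ and $e\geqslant1$. The inner expansion of $u_0$ has no negative powers of $z$, and the outer one has only negative powers. We can therefore add a Laurent polynomial to $u_0$ to obtain a rational function $u$ with
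\[
u_j^{\rm in}=0\ \ (j<\jout),\qquad u_j^{\rm out}=\frac{g_j^{\rm out}}{j+\gamma}\ \ (\jout\leqslant j\leqslant\jin),\qquad u_j^{\rm out}=0\ \ (j>\jin).
\]
The function $g-\Theta u$ is analytic on $\mathcal{R}$ by \eqref{analytic}, so its two expansions agree. Hence we also have $u_j^{\rm in}=g_j^{\rm in}/(j+\gamma)$ for $\jout\leqslant j\leqslant\jin$. By \eqref{multipliers}, the function $u$ satisfies \eqref{hyp} and its mirror image. Its dominant indices are thus at most $\jout+K$ in the middle of the outer collar, and at least $\jin-K$ in the middle of the inner collar. Between these two circles $u$ has at most $e$ poles. It follows that $\jout+K\geqslant\jin-K-e$.
\end{proof}

The exceptional index $j_0$ costs at most two circles.

\begin{Lemma}\label{anyannulus}
If the region $\mathcal{R}$ is an annulus, then $e(\mathcal{R})\leqslant w(\mathcal{R})+6K+2(q-1)(K+1)$.
\end{Lemma}

\begin{proof}
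List the circles $\nu(z)=\lambda$ in $\mathcal{R}$ that contain zeros of $\chi$, from the inside outward. As we move outward, $j(\lambda)$ can decrease only across these circles. If the list is empty, there is nothing to prove. If $j(\lambda)>j_0$ just outside the last circle, then $\jout>j_0$ and Lemma~\ref{annulus} applies.

Otherwise, let $\mathcal{C}$ be the first circle just outside of which $j(\lambda)\leqslant j_0$. Let $\mathcal{C}'$ be the last circle after $\mathcal{C}$ just inside of which $j(\lambda)\geqslant j_0$, and put $\mathcal{C}'=\mathcal{C}$ if there is none. Removing $\mathcal{C}$ and $\mathcal{C}'$ leaves at most three annuli, for which we keep the same $\gamma,\phi,j_0$. The innermost one contains no zero of $\chi$ or has $\jout>j_0$. The middle one, if present, has $\jin\leqslant j_0\leqslant\jout$. The outermost one contains no zero of $\chi$ or has $\jin<j_0$. So the conclusion of Lemma~\ref{annulus} holds for each of them. The points of $L$ on each removed circle are covered by $q-1$ disjoint open discs contained in that circle. Apply Lemma~\ref{disc} to these discs and add.
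\end{proof}

\begin{Proposition}\label{asymptotic}
If the zeros of $\chi$ generate a number field of degree at most $f$, then
\[
h\leqslant34\cdot3^f\log_3(4n).
\]
\end{Proposition}

\begin{proof}
Take a large integer $\lambda$. The zeros of $\chi$ other than $\pm1$ are covered by the three annuli
\[
0<\nu(\xi-1)<\lambda,\qquad 0<\nu(\xi+1)<\lambda,\qquad -\lambda<\nu(\xi)<0,
\]
together with the $q-2$ open unit discs centred at integers of $L$ that do not contain $\pm1$. These regions are disjoint. Lemmas~\ref{W}, \ref{disc}, and~\ref{anyannulus} give
\[
h\leqslant n-\deg W\leqslant2+18K+7q(K+1)\leqslant17qK,
\]
since $q\geqslant3$ and $K\geqslant2$. Finally, $q\epsilon\leqslant3^{[L:\Q_3]}\leqslant3^f$.
\end{proof}

\section{Rational zeros}\label{S:rational}

For small $n$, a closer look at the differential equation gives much better constants.

\begin{Assumption}
In this section, all zeros of $\chi$ are rational.
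\end{Assumption}

Recall $S,P,Q$ from Lemma~\ref{ODE}. Since $W\in\Q[\xi]$, the set $S$ is invariant under the Galois group of $\overline{\Q}_3$ over $\Q_3$.

Fix $x\in\Q_3$ and put $z=\xi-x$. Let $I=(\lambda_1,\lambda_2)$ be an open interval, possibly unbounded, that contains none of the values $\nu(\eta-x)$, $\eta\in S$. On the annulus $\nu(z)\in I$, expand
\[
zP=\sum_i\rho_iz^i,\qquad z^2Q=\sum_i\gamma_iz^i,\qquad \chi=\sum_ia_iz^i .
\]
The poles of $P$ are simple and have residues in $\Z_3$, so $\nu_\lambda(zP)\geqslant0$. The differential equation then gives $\nu_\lambda(z^2Q)\geqslant0$. Hence
\begin{equation}\label{coeffs}
\nu(\rho_i)+i\lambda\geqslant0,\qquad\nu(\gamma_i)+i\lambda\geqslant0\qquad(\lambda\in I).
\end{equation}
Put $F(e)=e(e-1)+\rho_0e+\gamma_0$. Comparing coefficients of $z^e$ in the differential equation multiplied by $z^2$, we obtain
\begin{equation}\label{recurrence}
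F(e)a_e+\sum_{i\ne0}\bigl((e-i)\rho_i+\gamma_i\bigr)a_{e-i}=0 .
\end{equation}

\begin{Lemma}\label{indicial}
Let $\lambda\in I$, and let $e$ be the number of zeros of $\chi$ in $\nu(z)>\lambda$, or in $\nu(z)\geqslant\lambda$. Then
\[
\nu(F(e))\geqslant\min\{\lambda-\lambda_1,\lambda_2-\lambda\}.
\]
\end{Lemma}

\begin{proof}
Call the minimum $T$. Applying \eqref{coeffs} near the ends of $I$, we find that $\nu(\rho_i)$ and $\nu(\gamma_i)$ are at least $T-i\lambda$ for $i\ne0$. The index $e$ is dominant for $\chi$ at $\lambda$, so $\nu(a_{e-i})\geqslant\nu(a_e)+i\lambda$. Now use \eqref{recurrence}.
\end{proof}

For $x\in\Q_3$ and $k\in\Z$, let $\Delta(x,k)$ be the closed disc $\nu(\xi-x)\geqslant k$ in $\overline{\Q}_3$. Its \emph{children} are the three discs $\Delta(y,k+1)$, $y\in\Q_3$, that it contains. We call $\Delta(x,k)$ \emph{occupied} if it meets $S$, and \emph{free} otherwise. A free disc $\Delta(x,k)$ is \emph{exposed} if $k-1<\nu(\eta-x)<k$ for some $\eta\in S$.

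\begin{Lemma}\label{free}
A free disc contains at most three zeros of $\chi$, and at most one unless it is exposed.
\end{Lemma}

\begin{proof}
Suppose that the free disc $\Delta(x,k)$ contains at least two zeros. Choose a closest pair of them. We may assume that one of the two is $x$, and we let $\lambda\geqslant k$ be the valuation of their difference. Then $\Delta(x,\lambda)$ contains $e\in\{2,3\}$ zeros. Take $I=(\lambda_1,\infty)$, where $\lambda_1=\max_{\eta\in S}\nu(\eta-x)<k$. In this case $\rho_i=\gamma_i=0$ for $i\leqslant0$. Lemma~\ref{indicial} gives $\nu(e(e-1))\geqslant\lambda-\lambda_1$. This forces $e=3$ and $\lambda=k$, which proves the first assertion.

Suppose moreover that the disc is not exposed, so that $\lambda_1\leqslant k-1$. Rescale $z$ so that $k=0$, and rescale $\chi$ so that it reduces to $z^3-z$ modulo $3$. Then $\nu(a_3)=0$ and $\nu(a_2)\geqslant1$, while $\nu(\rho_i),\nu(\gamma_i)\geqslant i$ by \eqref{coeffs}. For $e=3$, equation \eqref{recurrence} reads
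\[
6a_3+(2\rho_1+\gamma_1)a_2+(\rho_2+\gamma_2)a_1+\gamma_3a_0=0 .
\]
The first term has valuation $1$ and the others have valuation at least $2$, a contradiction.
\end{proof}

Call two occupied discs equivalent if they contain the same points of $S$. Equivalent discs are nested. So an equivalence class is a \emph{chain} $\{\Delta(x,k):k_1\leqslant k\leqslant k_2\}$, where $k_1=-\infty$ and $k_2=\infty$ are allowed. We have $k_1=-\infty$ for exactly one chain, whose discs contain all of $S$. The chains with $k_2=\infty$ correspond bijectively to the points of $S\cap\Q_3$, and for them we take that point as $x$.

\begin{Lemma}\label{chain}
For a chain as above, $\chi$ has at most five zeros with $k_1\leqslant\nu(\xi-x)<k_2$. It has at most three if $k_1$ or $k_2$ is infinite.
\end{Lemma}

\begin{proof}
Let $k_1\leqslant k<k_2$. The zeros at level $k$, that is, with $\nu(\xi-x)=k$, lie in two children of $\Delta(x,k)$. These are free and not exposed, since no $\eta\in S$ has $\nu(\eta-x)=k$. So there are at most two zeros at each level.

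We may take $I=(\lambda_1,k_2)$ with $\lambda_1<k_1$, or with $\lambda_1=-\infty$ if $k_1=-\infty$. Consider two successive levels among those that carry zeros. Lemma~\ref{indicial} gives integers $e_0<e_1<e_2$, whose consecutive differences are the numbers of zeros at these levels, with $\nu(F(e_i))\geqslant T$. Here $T>0$, and $T>1$ if both levels lie strictly between $k_1$ and $k_2-1$. Since $F$ is monic and quadratic,
\[
e_2-e_0=\frac{F(e_2)-F(e_1)}{e_2-e_1}-\frac{F(e_1)-F(e_0)}{e_1-e_0}.
\]
The denominators are $1$ or $2$, so $\nu(e_2-e_0)\geqslant T$. Hence $e_2-e_0=3$ and $T\leqslant1$.

Thus, apart from $k_1$ and $k_2-1$, at most one level carries zeros, and two successive such levels carry three zeros together. The result follows.
\end{proof}

\begin{Proposition}\label{explicit}
We have $n\leqslant10(n-h)+12$.
\end{Proposition}

\begin{proof}
Let $\delta_1=|S\cap\Q_3|$ and $\delta_2=|S\setminus\Q_3|$. If a chain has $k_2<\infty$, then its last disc has $j\in\{0,1,2,3\}$ occupied children, each of which starts a new chain. Let $n_j$ be the number of chains with a given $j$. The chains form a rooted tree with $\delta_1+n_0$ leaves, so
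\[
n_2+2n_3=\delta_1+n_0-1 .
\]
If $j\leqslant1$, then the last disc contains a point of $S$ that lies in none of its children. Such points are not in $\Q_3$, and they form a Galois-invariant set, so there are at least two of them. A point of $S$ arises in this way from at most one disc. Hence $n_0+n_1\leqslant\delta_2/2$.

Similarly, suppose that $\eta$ exposes $\Delta(x,k)$. Then $\eta\notin\Q_3$, its conjugates expose the same disc, and $\Delta(x,k)\cap\Q_3$ is the set of points of $\Q_3$ nearest to $\eta$. So there are at most $\delta_2/2$ exposed discs.

Every zero of $\chi$ is a point of $S\cap\Q_3$, or is counted in Lemma~\ref{chain}, or lies in a free child of the last disc of a chain. The chain with $k_1=-\infty$ has $k_2<\infty$, as $|S|\geqslant2$. By Lemmas~\ref{free} and~\ref{chain},
\begin{align*}
n&\leqslant4\delta_1+\sum_{j=0}^3(5+3-j)n_j-2+\delta_2\\
&\leqslant4\delta_1+8n_0+7n_1+6(\delta_1+n_0-1)-2+\delta_2\leqslant10\delta_1+8\delta_2-8 .
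\end{align*}
It remains to note that $\delta_1+\delta_2\leqslant\deg W+2\leqslant n-h+2$.
\end{proof}

\section{The strength of a design}\label{S:strength}

We can now prove the first of our main theorems.

\begin{Theorem}\label{main1}
Let $X$ be a $t$-design of degree $s$ in a compact connected symmetric space of rank one other than the circle. The following $(i)$--$(iii)$ hold:
\begin{enumerate}
\item[$(i)$] $10t\leqslant19s+12$.
\item[$(ii)$] If the inner products of $X$ lie in a number field of degree $f$, then $t\leqslant s+34\cdot3^f\log_3(4s)$.
\item[$(iii)$] There is an absolute constant $C$ such that $t\leqslant s+Cs/\sqrt{\log s}$ whenever $s\geqslant2$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We may assume that $h=t-s\geqslant1$. By Lemma~\ref{quasi} and Proposition~\ref{field}(i), the polynomial $\chi_X$ satisfies Assumption~\ref{A:quasi} with $n=s$, $\alpha=\alpha_0+1$, and $\beta=\beta_0$.

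(i) The inequality says that $s\leqslant10(2s-t)+12$. This is clear if $s\leqslant5(2s-t)$. Otherwise the zeros of $\chi_X$ are rational by Proposition~\ref{field}(ii), and Proposition~\ref{explicit} applies.

(ii) This is Proposition~\ref{asymptotic}.

(iii) Suppose that $h>6s/\sqrt{\log_3s}$. By Proposition~\ref{field}(i), we may take $f\leqslant16s^2/h^2<\frac12\log_3s$ in (ii). Then $h\leqslant34\sqrt{s}\log_3(4s)$, which is incompatible with our supposition for large $s$. The remaining values of $s$ are covered by $h\leqslant s$.
\end{proof}

\begin{Corollary}\label{sharp}
With $X$ as in Theorem~{\rm\ref{main1}}, if $t\geqslant2s-2$, then $s\leqslant32$. If $t\geqslant2s-1$, then $s\leqslant22$.
\end{Corollary}

Consider a symmetric association scheme with $d$ classes that is $Q$-polynomial with respect to a primitive idempotent $E$ of rank $m$. The columns of $E$ are distinct. After normalization they form a set of degree $d$ in the sphere of dimension $m-1$, called the \emph{standard embedding}.

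\begin{Corollary}
If $m\geqslant3$, then the strength of the standard embedding is at most $d+306\log_3(4d)$.
\end{Corollary}

\begin{proof}
Suzuki \cite{Suzuki} showed that such a scheme has at most two $Q$-polynomial orderings. These are permuted by $\operatorname{Aut}(\C)$, so the entries of $E$ lie in a field of degree at most two; cf.~\cite{MW}. Apply Theorem~\ref{main1}(ii).
\end{proof}

\begin{Remark}
The circle has to be excluded, since a regular $(2s+1)$-gon has degree $s$ and strength $2s$. What fails for it is \eqref{increasing}. We do not expect the constants in Corollary~\ref{sharp} to be optimal. On the other hand, our method cannot reach below $t=s$, because Lemma~\ref{quasi} then imposes no condition.
\end{Remark}

\section{The head of a distance-regular graph}\label{S:DRG}

Let $\Gamma$ be a distance-regular graph with vertex set $X$, valency $k\geqslant3$, diameter $D\geqslant2$, and intersection numbers $a_i,b_i,c_i$; cf.~\cite{BCN}. Its \emph{head} is the largest $r$ such that $(c_i,a_i,b_i)=(c_1,a_1,b_1)$ for $1\leqslant i\leqslant r$. Put $\ell=D-r\geqslant1$, $a=a_1$, and $b=b_1$, so that $k=a+b+1$. Until the statement of Theorem~\ref{main2} we assume that $r\geqslant2$. Then $c_2=1$, so each neighbourhood is a disjoint union of at least two cliques of size $a+1$. Hence $b\geqslant a+1$ and $b\geqslant2$.

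Let $p_i$ and $\widehat p_i$ be the solutions of
\[
y_{i+1}=(\theta-a_i)y_i-b_{i-1}c_iy_{i-1},\qquad1\leqslant i\leqslant D,
\]
with $(p_0,p_1)=(1,\theta)$ and $(\widehat p_0,\widehat p_1)=(0,1)$. The zeros of $p_{D+1}$ are simple and are the eigenvalues of $\Gamma$. The residue of $\widehat p_{D+1}/p_{D+1}$ at an eigenvalue of multiplicity $m$ is $m/|X|$. Every solution of the recurrence satisfies $y_{D+1}=T_0y_{r+1}-T_1y_r$, where $T_0,T_1$ are fixed polynomials in $\theta$ of degrees $\ell$ and $\ell-1$.

Substitute $\theta=a+\sqrt b\,(z+z^{-1})$, and write $f^*(z)=f(z^{-1})$. Define
\[
\varphi=z^{-1}\Bigl(z-\frac1{\sqrt b}\Bigr)\Bigl(z+\frac{a+1}{\sqrt b}\Bigr),\qquad T=\sqrt b\,zT_0-T_1,\qquad H=\varphi T .
\]
Observe that $\varphi-\varphi^*=(k/b)(z-z^{-1})$. For $1\leqslant i\leqslant r+1$, the recurrence gives
\[
(z-z^{-1})p_i=b^{i/2}(z^i\varphi-z^{-i}\varphi^*),\qquad (z-z^{-1})\widehat p_i=b^{(i-1)/2}(z^i-z^{-i}).
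\]
Therefore
\begin{equation}\label{charpoly}
(z-z^{-1})p_{D+1}=b^{r/2}(z^rH-z^{-r}H^*),\qquad (z-z^{-1})\widehat p_{D+1}=b^{(r-1)/2}(z^rT-z^{-r}T^*).
\end{equation}
The exponents of $z$ in $T$ lie between $1-\ell$ and $\ell+1$. Those in $H$ lie between $-\ell$ and $\ell+2$. So
\[
A=z^\ell H,\qquad B=z^{\ell+2}H^*
\]
are polynomials of degree at most $2\ell+2$, with the same coefficients in opposite orders. Put $N=2r+2$ and
\[
Y=z^NA-B,\qquad U=z^{2\ell+2}(z-z^{-1})^2TT^*,\qquad V=NAB+z(A'B-AB').
\]
The polynomials $U$ and $V$ have degree at most $4\ell+4$. By \eqref{charpoly}, the zeros of $Y$ other than $\pm1$ are simple and correspond to eigenvalues of $\Gamma$, while $\pm1$ have multiplicity at most three.

\begin{Lemma}\label{UV}
The following $(i)$, $(ii)$ hold:
\begin{enumerate}
\item[$(i)$] At each zero of $Y$ other than $\pm1$, some non-trivial rational linear combination of $U$ and $V$ vanishes.
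\item[$(ii)$] If $r+1>9(\ell+1)$, then $U$ and $V$ are linearly independent over $\C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $m$ be the multiplicity of the corresponding eigenvalue. By \eqref{charpoly}, at this zero we have
\[
\frac{m}{|X|}\,z\frac{d}{dz}\bigl(z^rH-z^{-r}H^*\bigr)=(z-z^{-1})(z^rT-z^{-r}T^*).
\]
Multiply by $z^{2\ell+2}$ and by the common value of $z^rH$ and $z^{-r}H^*$. The left side becomes $mV/|X|$. The right side becomes $z^{2\ell+2}(z-z^{-1})TT^*(\varphi^*-\varphi)=-(k/b)U$.

(ii) We have $U\ne0$. Suppose that $V=cU$, and put $F=z^NA/B$. Then
\[
\frac{F'}{F}=\frac{V}{zAB}=c\,\frac{(z-z^{-1})^2}{z\varphi\varphi^*}.
\]
Taking residues, the orders of $F$ at $0$ and at $1/\sqrt b$ are
\[
-\frac{cb}{a+1}\qquad\text{and}\qquad\frac{cb(b-1)}{k(a+2)} .
\]
The first is at least $N-(2\ell+2)$, and the second is at most $2\ell+2$ in absolute value. Since $k\leqslant2b$ and $b\geqslant2$, we have $(a+1)(b-1)\geqslant k(a+2)/8$. Hence $N\leqslant9(2\ell+2)$, contrary to the assumption.
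\end{proof}

The second main theorem is as follows.

\begin{Theorem}\label{main2}
Let $\Gamma$ be a distance-regular graph with valency at least three, diameter $D\geqslant2$, and head $r$. The following $(i)$, $(ii)$ hold:
\begin{enumerate}
\item[$(i)$] $r+1\leqslant\bigl(12\log_2(r+1)+40\bigr)(D-r+1)$.
\item[$(ii)$] If the eigenvalues of $\Gamma$ lie in a number field of degree $f$, then
\[
2r\leqslant D+1+34\cdot9^f\log_3(4D+4).
\]
\end{enumerate}
\end{Theorem}

\begin{proof}
(i) Suppose that the inequality fails. Then $r\geqslant2$ and $r+1>9(\ell+1)$. We work over $\overline{\Q}_2$. Multiply $T$ by a constant so that $\nu_0(A)=\nu_0(B)=0$. This multiplies $U$ and $V$ by the same constant, so Lemma~\ref{UV} remains valid. We will bound $\nu_0(V)$ from above and from below.

For small $\lambda>0$, consider the Laurent expansion of $V/(AB)=N+zA'/A-zB'/B$ on the circle $\nu(z)=\lambda$. Its constant term is $N$ plus the number of zeros of $A$ minus the number of zeros of $B$ in $\nu(z)>0$. This is an integer strictly between $0$ and $2N$. Letting $\lambda$ tend to $0$, we get
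\begin{equation}\label{upper}
\nu_0(V)\leqslant\log_2(2N).
\end{equation}

The reduction of $Y$ has degree at least $N$, and $\nu_0(Y)=0$. So $Y=Y_0Y_1$, where $Y_0$ is monic of degree at least $N$, all its zeros have $\nu\geqslant0$, and $\nu_0(Y_0)=\nu_0(Y_1)=0$. Let $z_1,z_2,\dots$ be the zeros of $Y_0$ other than $\pm1$. At these points $z^NA=B$, and hence $V=zAY'=zAY_1Y_0'$. Thus
\begin{equation}\label{conductor}
\nu\bigl(V(z_j)/Y_0'(z_j)\bigr)\geqslant0 .
\end{equation}

By Lemma~\ref{UV}(ii), the set $\mathcal{L}=\{y\in\Q_2U+\Q_2V:\nu_0(y)\geqslant0\}$ is a free $\Z_2$-module of rank two. Its primitive elements have $\nu_0<1$. Choose primitive elements $y_1,\dots,y_6$ representing the six points of the projective line of $\mathcal{L}/4\mathcal{L}$, and put $\Psi=y_1\cdots y_6$. By Lemma~\ref{UV}(i), a primitive element of $\mathcal{L}$ vanishes at $z_j$. So one of the $y_i$ has $\nu(y_i(z_j))\geqslant2$. All of them have $\nu(y_i(z_j))\geqslant\nu_0(y_i)$. Therefore
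\begin{equation}\label{gain}
\nu(\Psi(z_j))\geqslant\nu_0(\Psi)+1 .
\end{equation}

Let $M=\lfloor\log_2(2N)\rfloor+1\leqslant\log_2(r+1)+3$, and put $Z=(z^2-1)^3V\Psi^M$. Then
\[
\deg Z\leqslant6+(4+24M)(\ell+1)\leqslant\bigl(24\log_2(r+1)+80\bigr)(\ell+1)<N .
\]
It follows that
\[
\frac{Z}{Y_0}=\sum_j\frac{Z(z_j)}{Y_0'(z_j)}\cdot\frac1{z-z_j}.
\]
By \eqref{conductor} and \eqref{gain}, we obtain $\nu_0(Z)\geqslant M(\nu_0(\Psi)+1)$. This means that $\nu_0(V)\geqslant M$, contradicting \eqref{upper}.

(ii) We may assume that $h:=2r-D-1=r-\ell-1\geqslant1$. Put $\xi=(z+z^{-1})/2$. By \eqref{charpoly}, $p_{D+1}$ is a linear combination of the Chebyshev polynomials $(z^{j+1}-z^{-j-1})/(z-z^{-1})$ in $\xi$ with $j\geqslant h$. Hence its monic multiple satisfies Assumption~\ref{A:quasi} with $\alpha=\beta=\frac32$ and $n=D+1$. Its zeros $(\theta-a)/(2\sqrt b)$ lie in a field of degree at most $2f$. Apply Proposition~\ref{asymptotic}.
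\end{proof}

\begin{Remark}
By Theorem~\ref{main2}(i), there is an absolute constant $c>0$ such that every distance-regular graph with valency at least three and sufficiently large diameter $D$ has girth at most $2D-cD/\log D$. By Theorem~\ref{main2}(ii), the girth is at most $D+O(\log D)$ when the eigenvalues are integers. It would be interesting to remove this hypothesis. The counterpart of Proposition~\ref{field} is missing here, because the multiplicities of a distance-regular graph need not be distinct.
\end{Remark}

\end{document}
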